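\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Noncommutative duality, clustering, and three-query\\ locally correctable codes in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
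A linear code is locally correctable with three queries if each of its symbols can be recomputed from many disjoint triples of symbols. Over a fixed finite field, such codes must be exponentially long. Over the real and complex numbers it has been open whether their length can be polynomial in their dimension. The best lower bound known to us, due to Dvir, Saraf and Wigderson, is slightly more than quadratic.

We prove that polynomial length is impossible. In characteristic zero, a three-query locally correctable code of length $n$ and error parameter $\delta$ has dimension $d\le\delta^{-14}n^{o(1)}$. For fixed $\delta$ we obtain $n\ge d^{\,\Omega(\log\log d/\log\log\log d)}$. The same method shows that linear two-server private information retrieval in characteristic zero requires communication $(\log d)^{2-o(1)}$ on a database of size $d$.

Our main tool is the noncommutative duality that underlies tensor scaling. We use it to bring a system of linear relations among subspaces into a stochastic position, where hypercontractivity of the pattern of relations bounds the dimension of their span.
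\end{abstract}

\tableofcontents

\section{Introduction and summary of results}

A locally correctable code allows any symbol of a corrupted codeword to be repaired after reading only a few symbols. For linear codes this is a property of the rows $v_1,\dots,v_n$ of a generator matrix. We use the standard normal form \cite{KT00,BDWY11,DSW17}.

\begin{definition}[Locally correctable code]\label{def:lcc}
A \emph{$(3,\delta)$-LCC} of length $n$ over a field $\F$ is a list $v_1,\dots,v_n$ of vectors in an $\F$-vector space with the following property. For every $i\in[n]$ there is a family $M_i$ of at least $\delta n$ pairwise disjoint triples of indices such that $v_i\in\operatorname{span}\{v_j:j\in T\}$ for all $T\in M_i$. The \emph{dimension} of the code is $d=\dim\operatorname{span}\{v_1,\dots,v_n\}$.
\end{definition}

We regard triples as ordered, and we allow an index to be repeated within a triple. The vectors may be repeated or zero. Nothing is assumed about the coefficients that express $v_i$ in terms of a triple.

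How large can $d$ be in terms of $n$? In particular, can it be a fixed power of $n$ when $\F=\R$ or $\C$? This question and its relatives arise in several areas.

\begin{itemize}
\item \textbf{Coding theory.} Woodruff~\cite{Woo12} proved $n=\Omega(d^2)$ over every field, for fixed $\delta$. Kothari and Manohar~\cite{KM24} proved an exponential lower bound over each fixed finite field, which was sharpened by Yankovitz~\cite{Yan24} and, for binary codes, by Alrabiah and Guruswami~\cite{AG24}. These exponential bounds deteriorate as the field grows. They do not apply in characteristic zero, since a real code need not survive reduction modulo any small prime.

\item \textbf{Incidence geometry.} With pairs in place of triples, Definition~\ref{def:lcc} describes a robust Sylvester--Gallai configuration. Over $\C$ its dimension is bounded in terms of $\delta$ alone, by work of Barak, Dvir, Wigderson and Yehudayoff~\cite{BDWY11}. For triples, Dvir, Saraf and Wigderson~\cite{DSW17} proved $n\ge d^{2+\lambda}$ over $\R$, for a small constant $\lambda>0$. To our knowledge this has remained the best bound. Codes whose correction formulas have bounded coefficients are treated in~\cite{ADSW14}.

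\item \textbf{Matrix rigidity.} Dvir~\cite{Dvi11} showed that strong lower bounds for locally correctable codes with many queries would give explicit rigid matrices. Three queries is the first case in which the real problem is not understood. Already here, arguments that use only the formal rules of linear span cannot get beyond $d\approx\sqrt n$ \cite{DGGW20}.

\item \textbf{Private information retrieval.} A linear two-server scheme~\cite{CGKS98} is a two-query locally decodable code whose symbols are vectors. Exponential lower bounds on the length are known for scalar symbols over any field~\cite{DS07} and for short vectors over small fields~\cite{GKST06,WdW05}. For general two-server schemes the bound of~\cite{WdW05} is a constant multiple of $\log d$ bits.
\end{itemize}

\subsection{Scaling and rank bounds}

B\"urgisser, Garg, Oliveira, Walter and Wigderson~\cite{BGOWW18} study a product of matrix groups acting on a tensor, and call the infimum of the squared norm over an orbit the \emph{capacity}. Their work rests on a duality from geometric invariant theory~\cite{KN79}. Either the capacity vanishes, and this is witnessed by subspaces on which the tensor is too concentrated, or the tensor can be brought close to a \emph{stochastic} position. Stochasticity consists of one equation for each factor of the group, saying that a certain marginal is a multiple of the identity.

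We apply this duality to the linear relations of a code. The group has one factor for each low-dimensional cluster of vectors. We remove the few relations that witness instability, and use the stochasticity equations to compare each part of a codeword with its neighbours. We need neither the algorithm of~\cite{BGOWW18} nor its bounds on invariant polynomials.

Scaling has been used for rank bounds before. Matrix scaling was introduced for this purpose in~\cite{BDWY11}. Dvir, Garg, Oliveira and Solymosi~\cite{DGOS18} extended the method to matrices with block entries by means of operator scaling, and theirs is the closest precursor of our Section~\ref{sec:duality}. Both papers need a \emph{design}: no two coordinates may occur together in many relations. A three-query code need not be a design, because one pair of indices can lie in triples of many different families $M_i$. Such \emph{heavy pairs} are also a central difficulty in~\cite{DSW17,KM24}. The idea of extracting clusters from them appears in~\cite{DSW17}.

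\subsection{Our results}

\paragraph{Technical results.}
All logarithms are natural.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $n_0$ such that every $(3,\delta)$-LCC of length $n\ge n_0$ over a field of characteristic zero has dimension
\[
d\;\le\;\delta^{-14}\,n^{60\log\log\log n/\log\log n}.
\]
In particular, $n\ge d^{\,\Omega(\log\log d/\log\log\log d)}$ for fixed $\delta>0$.
\end{theorem}

So there is no family of such codes of polynomial length, even if $\delta=n^{-o(1)}$. We know of no family in characteristic zero with fixed $\delta$ and unbounded dimension, and the theorem does not decide whether one exists.

Our second result concerns two queries and vector-valued symbols.

\begin{theorem}[Two queries]\label{thm:two}
Let $U_1,\dots,U_N,U'_1,\dots,U'_N$ be subspaces of dimension at most $k\ge1$ in a vector space of characteristic zero, and let $v_1,\dots,v_d$ be linearly independent. Suppose that for each $i$ there is a random pair $(a,b)\in[N]^2$ such that $v_i\in U_a+U'_b$ always, and each of $a$ and $b$ takes any given value with probability at most $1/(\delta N)$. If $N\ge d\ge(2/\delta)^8$, then
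\[
(\log d)^2\le 1728\,\log N\cdot\log\log N\cdot\log(2k).
\]
\end{theorem}

It follows that linear two-server private information retrieval in characteristic zero needs communication $\Omega((\log d/\log\log d)^2)$, even when a field element costs one unit (Corollary~\ref{cor:pir}).

\paragraph{Conceptual contributions.}
We replace the design condition by \emph{hypercontractivity}. Theorem~\ref{thm:dim} bounds the dimension of a system of relations whenever every two of its positions satisfy a hypercontractive inequality. The advantage of this condition is that it can be created. A sufficiently dense system of three-term relations acquires it after reweighting, and so contains a large piece of small dimension (Proposition~\ref{prp:three}).

This makes heavy pairs useful. Treating a heavy pair as one subspace turns four-term relations into a dense system of three-term relations, and we obtain low-dimensional clusters. We then repeat the argument with clusters in place of vectors. Because the clusters are subspaces, the scaling has to be noncommutative.

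Two further ingredients have classical sources. The reweighting is a weighted form of passing to a subgraph that maximizes a normalized density, as in Erd\H{o}s and Simonovits~\cite{ES70} and Tomon~\cite{Tom24}. The dimension count follows Li's use~\cite{Li80} of Moser iteration~\cite{Mos60} to bound multiplicities of eigenvalues. For graphs, a related link between multiplicity and small-set expansion is due to Arora, Barak and Steurer~\cite{ABS15}.

\subsection{Plan of the paper}

Section~\ref{sec:opt} attaches a capacity to a system of relations. Section~\ref{sec:duality} proves the dimension bound, and Section~\ref{sec:reweight} applies it to three-term relations. The main theorem is proved in Section~\ref{sec:lcc}, and the results on two queries in Section~\ref{sec:pir}. Section~\ref{sec:open} lists open problems. Appendix~\ref{app} contains two routine reductions. By the first of them, we may and do work over $\C$. The proofs use no results from the cited papers.

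\section{Linear relations as an optimization problem}\label{sec:opt}

Let $V$ be a finite-dimensional complex vector space. Inner products are conjugate-linear in the first argument.

\begin{definition}[System of relations]
A \emph{system of relations} of arity $q\ge2$ and width $k\ge1$ consists of the following data.
\begin{itemize}
\item Disjoint finite sets $\cX_1,\dots,\cX_q$ of \emph{blocks}, and a subspace $U_x\subseteq V$ of dimension at most $k$ for each block $x$.
\item A finite set $E$ of \emph{relations}. Each $e\in E$ comes with blocks $x_l(e)\in\cX_l$ and vectors $u_l(e)\in U_{x_l(e)}$, for $l\in[q]$, such that $u_1(e)+\dots+u_q(e)=0$.
\end{itemize}
If $x=x_l(e)$, we write $x\in e$ and $u_{e,x}=u_l(e)$.
\end{definition}

Different blocks may carry the same subspace, and the vectors $u_{e,x}$ may vanish.

Fix positive numbers $\nu_e$ and $D_x$, and choose an inner product on each $U_x$, independently for each block. On the group $G=\prod_x\GL(U_x)$ define
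\begin{equation}\label{eq:cap}
f(g)=\prod_{e\in E}\Bigl(1+\sum_{x\in e}\|g_xu_{e,x}\|^2\Bigr)^{\nu_e}\ \prod_x|\det g_x|^{-2D_x}.
\end{equation}
The \emph{capacity} of the system is $\inf_{g\in G}f(g)$. When the exponents are rational, a power of $f$ is the squared norm along an orbit in a tensor product of representations of $G$, twisted by determinants. So this is a capacity of the kind studied in~\cite{BGOWW18}. As in that setting, the conditions for a minimum separate into one equation per block.

\begin{lemma}[Stochastic position]\label{lem:stoch}
If the capacity is attained, then there are inner products on the spaces $U_x$ and numbers $r_e>0$ such that
\begin{equation}\label{eq:stoch}
\sum_{e\ni x}r_e\,u_{e,x}u_{e,x}^\dagger=D_x\,I_{U_x}\quad\text{for all }x,
\qquad
r_e\sum_{x\in e}\|u_{e,x}\|^2\le\nu_e\quad\text{for all }e.
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be a minimizer, and give $U_x$ the new inner product $\ip{g_xu}{g_xu'}$. The function~\eqref{eq:cap} for the new inner products is a constant multiple of $h\mapsto f(gh)$, so it is minimal at the identity. Put $r_e=\nu_e/(1+\sum_{x\in e}\|u_{e,x}\|^2)$, using the new norms. This gives the inequality in~\eqref{eq:stoch}.

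For a Hermitian operator $H$ on $U_x$, differentiate the logarithm of the new function along $h_x=e^{\tau H/2}$ at $\tau=0$. We get
\[
\sum_{e\ni x}r_e\ip{u_{e,x}}{Hu_{e,x}}-D_x\tr H=0 .
\]
Since $H$ is arbitrary, this is the equation in~\eqref{eq:stoch}.
\end{proof}

\section{Noncommutative duality and the dimension bound}\label{sec:duality}

The following condition involves only the pattern of the relations, and not the vectors.

\begin{definition}[Mixing]\label{def:mix}
Let $1\le p<2$ and $\Lambda\ge1$. A probability distribution $\nu$ on $E$ is \emph{$(p,\Lambda)$-mixing} if there are strictly positive probability vectors $\pi_l$ on $\cX_l$ with the two properties below. We write $\pi(x)=\pi_l(x)$ for $x\in\cX_l$.
\begin{enumerate}
\item[(M1)] $\nu\{e:x\in e\}\le\Lambda\,\pi(x)$ for every block $x$.
\item[(M2)] For all $l\ne l'$ and all nonnegative functions $F$ on $\cX_l$ and $F'$ on $\cX_{l'}$,
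\[
\E_{e\sim\nu}\bigl[F(x_l(e))\,F'(x_{l'}(e))\bigr]\le\Lambda\,\|F\|_{L^p(\pi_l)}\|F'\|_{L^p(\pi_{l'})}.
\]
\end{enumerate}
\end{definition}

For $p=1$, property (M2) says that two blocks $x,y$ lie in a random relation with probability at most $\Lambda\pi(x)\pi(y)$. This is a design condition. For $p$ close to $2$ it is much weaker.

\begin{theorem}[Dimension bound]\label{thm:dim}
Consider a system of arity $q$ and width $k$ with $|\cX_l|\le N$ for all $l$. Let $\nu$ be a $(p,\Lambda)$-mixing distribution on its relations, and let $L\ge1$ be an integer. Then there is a subspace $W\subseteq V$ with
\[
\nu\{e:u_1(e),\dots,u_q(e)\in W\}\ge\tfrac12
\qquad\text{and}\qquad
\dim W\le qk\,(4q^3k^2\Lambda)^{2L}\,N^{(p-1)^L}.
\]
\end{theorem}

\subsection{Analysis sketch}

The proof has three steps.
\begin{enumerate}
\item We delete at most half of the relations and shrink the subspaces, so that no block has its vectors concentrated on a proper subspace.
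\item This condition is a test of Hilbert--Mumford type. It implies that the capacity is attained, so the system can be put in stochastic position.
\item In that position, the size of a codeword at a block is at most a multiple of its average size at neighbouring blocks. Mixing then forces every codeword to be spread out, and a space of such codewords has small dimension.
\end{enumerate}

\subsection{Stability and the capacity}

\begin{lemma}\label{lem:peel}
Let $\nu$ be a probability distribution on $E$, and let the $\pi_l$ be strictly positive probability vectors. One can delete relations of total weight at most $1/2$, and replace each $U_x$ by a subspace, so that the result is a system of relations with
\begin{equation}\label{eq:stable}
\nu\{e\ni x:u_{e,x}\notin U'\}\ge\frac{\pi(x)}{2qk}
\qquad\text{for every $x$ and every subspace }U'\subsetneq U_x .
\end{equation}
Here only surviving relations are counted, with their original weights.
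\end{lemma}

\begin{proof}
As long as some pair $(x,U')$ violates~\eqref{eq:stable}, delete the relations counted on the left and replace $U_x$ by $U'$. Each block is treated at most $k$ times, because $\dim U_x$ drops each time. The deleted weight is therefore at most $k\sum_x\pi(x)/(2qk)=1/2$.
\end{proof}

\begin{lemma}\label{lem:attained}
If \eqref{eq:stable} holds and $D_x=\pi(x)/(4q^2k^2)$, then the capacity is attained.
\end{lemma}

\begin{proof}
Blocks with $U_x=0$ play no role, so we ignore them. Let $z\in U_x$ be a unit vector. Apply~\eqref{eq:stable} to $U'=z^\perp$. The relations $e\ni x$ with $\ip z{u_{e,x}}\ne0$ have weight at least $2qkD_x$. These inner products stay bounded away from zero in a neighbourhood of $z$. By compactness of the unit spheres, there is $c>0$ such that
\[
\nu\{e\ni x:|\ip z{u_{e,x}}|^2\ge c\}\ge2qkD_x
\]
for all $x$ and all unit vectors $z\in U_x$.

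Let $\lambda_{x,1}\ge\lambda_{x,2}\ge\dots>0$ be the eigenvalues of $g_x^\dagger g_x$, and let $z$ be a unit eigenvector for $\lambda_{x,1}$. Then $\|g_xu\|^2\ge\lambda_{x,1}|\ip zu|^2$ for $u\in U_x$. Also $\log(1+\sum_{l=1}^q a_l)\ge\frac1q\sum_{l=1}^q\log(1+a_l)$ for $a_l\ge0$. Since $\dim U_x\le k$, we obtain
\begin{align*}
\log f(g)&\ge\sum_xD_x\Bigl(2k\log(1+c\lambda_{x,1})-\sum_j\log\lambda_{x,j}\Bigr)\\
&\ge\sum_xD_x\sum_j\bigl(2\log(1+c\lambda_{x,j})-\log\lambda_{x,j}\bigr).
\end{align*}
The function $2\log(1+c\lambda)-\log\lambda$ is bounded below on $(0,\infty)$ and tends to infinity at both ends. Hence the sublevel sets of $f$ are compact subsets of $G$, and $f$ has a minimum.
\end{proof}

\subsection{Proof of the dimension bound}

For a nonnegative function $F$ on the set of all blocks, put $\|F\|_r=\max_l\|F\|_{L^r(\pi_l)}$ and
\[
(AF)(x)=\frac1{\pi(x)}\sum_{e\ni x}\nu_e\sum_{y\in e,\ y\ne x}F(y).
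\]

\begin{lemma}\label{lem:moser}
If $\nu$ is $(p,\Lambda)$-mixing, then $\|AF\|_{r/(p-1)}\le q\Lambda\|F\|_r$ for all $r\in[p,\infty]$. For $p=1$ we read $r/(p-1)$ as $\infty$.
\end{lemma}

\begin{proof}
Let $p'=p/(p-1)$ be the dual exponent. For $F'\ge0$ on $\cX_l$, property (M2) gives
\[
\sum_{x\in\cX_l}\pi(x)F'(x)(AF)(x)=\sum_{l'\ne l}\E_\nu\bigl[F'(x_l)F(x_{l'})\bigr]\le q\Lambda\|F'\|_{L^p(\pi_l)}\|F\|_p .
\]
Thus $\|AF\|_{p'}\le q\Lambda\|F\|_p$. This settles the case $p=1$, since $\|F\|_1\le\|F\|_r$.

By (M1) we have $A1\le q\Lambda$, which settles the case $r=\infty$. Otherwise write $r=ap$ with $a\ge1$. Jensen's inequality gives $(AF)^a\le(q\Lambda)^{a-1}A(F^a)$ pointwise. Therefore
\[
\|AF\|_{ap'}^a\le(q\Lambda)^{a-1}\|A(F^a)\|_{p'}\le(q\Lambda)^a\|F^a\|_p=(q\Lambda)^a\|F\|_r^a ,
\]
and $ap'=r/(p-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Discard relations of weight zero and apply Lemma~\ref{lem:peel}. From now on $U_x$ denotes the shrunken subspace. Let $W=\sum_xU_x$. It contains the vectors of all surviving relations, and these have weight at least $1/2$. By Lemmas~\ref{lem:attained} and~\ref{lem:stoch}, the surviving system satisfies~\eqref{eq:stoch} with $D_x=\pi(x)/(4q^2k^2)$ for suitable inner products.

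Let $\cK\subseteq\bigoplus_xU_x$ be the space of all $\varphi=(\varphi(x))_x$ such that
\begin{equation}\label{eq:kernel}
\sum_{x\in e}\ip{u_{e,x}}{\varphi(x)}=0\qquad\text{for every surviving relation }e.
\end{equation}
A linear functional $\xi$ on $W$ defines an element of $\cK$ by $\xi(u)=\ip{\varphi(x)}u$ for $u\in U_x$. The map $\xi\mapsto\varphi$ is conjugate-linear and injective. Hence $\dim W\le\dim\cK$.

Let $\varphi\in\cK$ and $F(x)=\|\varphi(x)\|$. By~\eqref{eq:stoch} and~\eqref{eq:kernel}, with sums over surviving relations,
\[
D_x\varphi(x)=\sum_{e\ni x}r_eu_{e,x}\ip{u_{e,x}}{\varphi(x)}
=-\sum_{e\ni x}r_eu_{e,x}\sum_{y\in e,\ y\ne x}\ip{u_{e,y}}{\varphi(y)}.
\]
We have $r_e\|u_{e,x}\|\,\|u_{e,y}\|\le\nu_e$ by~\eqref{eq:stoch}. It follows that $F\le4q^2k^2AF$, where $A$ is defined by the original distribution $\nu$.

Put $C=4q^3k^2\Lambda$ and $\eta=(p-1)^L\in[0,1)$. Applying Lemma~\ref{lem:moser} $L$ times, starting from $r=2$, gives
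\begin{equation}\label{eq:spread}
\|F\|_{2/\eta}\le C^L\|F\|_2 .
\end{equation}

Give $\cK$ the norm $\|\varphi\|_\cK^2=\sum_x\pi(x)\|\varphi(x)\|^2$, so that $\|F\|_2\le\|\varphi\|_\cK$. By~\eqref{eq:spread},
\[
\|\varphi(x)\|^2\le C^{2L}\pi(x)^{-\eta}\|\varphi\|_\cK^2\qquad\text{for every }x.
\]
The evaluation map $\varphi\mapsto\varphi(x)$ has rank at most $k$. So its squared Frobenius norm is at most $kC^{2L}\pi(x)^{-\eta}$. For an orthonormal basis $(\varphi_j)$ of $\cK$ we conclude that
\[
\dim\cK=\sum_x\pi(x)\sum_j\|\varphi_j(x)\|^2\le kC^{2L}\sum_x\pi(x)^{1-\eta}\le qkC^{2L}N^\eta .
\]
The last step uses the concavity of $t\mapsto t^{1-\eta}$ on each $\cX_l$.
\end{proof}

\section{Reweighting and three-term relations}\label{sec:reweight}

We now produce mixing distributions by solving a second optimization problem, this time with one scalar variable per block. Let the relations of a nonempty system carry weights $w_e>0$. Fix $0<\alpha<1$ and put $s=(1+\alpha)/2$. Let
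\begin{equation}\label{eq:Phi}
\Phi=\max_{\pi_1,\dots,\pi_q}\ \sum_{e\in E}w_e\prod_{l=1}^q\pi_l(x_l(e))^s ,
\end{equation}
where $\pi_l$ ranges over the probability vectors on $\cX_l$. Fix a maximizer, and remove the blocks with $\pi_l(x)=0$ together with the relations that contain them.

\begin{lemma}\label{lem:reweight}
The distribution $\nu_e=\Phi^{-1}w_e\prod_l\pi_l(x_l(e))^s$ is $(1/s,1)$-mixing.
\end{lemma}

\begin{proof}
Put $p=1/s$, and let $F_l\ge0$ be a function on $\cX_l$ that is not identically zero. Substitute the probability vectors $\pi_lF_l^p/\|F_l\|_{L^p(\pi_l)}^p$ into~\eqref{eq:Phi}. By maximality,
\[
\E_\nu\prod_lF_l(x_l)\le\prod_l\|F_l\|_{L^p(\pi_l)} .
\]
Taking all but two of the functions equal to $1$ gives (M2).

Next take $F_l=1+\varepsilon\psi$ for a real function $\psi$, and all other functions equal to $1$. For small $\varepsilon$ of either sign,
\[
1+\varepsilon\,\E_\nu\psi(x_l)\le1+\varepsilon\,\E_{\pi_l}\psi+O(\varepsilon^2).
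\]
So $x_l(e)$ has distribution exactly $\pi_l$, and (M1) holds.
\end{proof}

A maximizer could be concentrated on a single relation, in which case Theorem~\ref{thm:dim} would say nothing. For three-term relations a density condition rules this out.

\begin{proposition}\label{prp:three}
Consider a nonempty system of arity $3$ and width $k$ with weights $w_e>0$. Assume that $|\cX_l|\le N$ for all $l$, where $N\ge16$. Suppose that each relation has a label $i(e)$, that $u_1(e)=v_{i(e)}$ depends only on the label, and that
\begin{equation}\label{eq:smooth}
w\{e:i(e)=i,\ x\in e\}\le1\qquad\text{for all labels $i$ and all }x\in\cX_2\cup\cX_3 .
\end{equation}
Then for every $0<\alpha<1$ there is a subspace of dimension at most $(2k)^{36\alpha^{-1}\log\log N}$ that contains $v_i$ for at least
\[
\frac{w(E)}{2\,\bigl(|\cX_1|\,|\cX_2|\,|\cX_3|\bigr)^{(1+\alpha)/2}}
\]
labels $i$.
\end{proposition}

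\begin{proof}
Apply Theorem~\ref{thm:dim} to the distribution $\nu$ of Lemma~\ref{lem:reweight}. Here $p-1=(1-\alpha)/(1+\alpha)\le e^{-\alpha}$. Choose $L=\lceil\alpha^{-1}\log\log N\rceil$, so that $N^{(p-1)^L}\le e$ and $L\le2\alpha^{-1}\log\log N$. We get a subspace $W$ with
\[
\dim W\le9k\,(108k^2)^{2L}\le(2k)^{14L+4}\le(2k)^{36\alpha^{-1}\log\log N}.
\]

Let $I'$ be the set of labels $i$ with $v_i\in W$. The relations with a label in $I'$ have $\nu$-weight at least $1/2$. Since $s\ge1/2$ and all probabilities are at most $1$,
\[
\frac\Phi2\le\sum_{i\in I'}\ \sum_{e:\,i(e)=i}w_e\,\pi_2(x_2(e))^{1/2}\,\pi_3(x_3(e))^{1/2}.
\]
For fixed $i$, condition~\eqref{eq:smooth} gives $\sum_{e:\,i(e)=i}w_e\pi_l(x_l(e))\le1$ for $l=2,3$. By the Cauchy--Schwarz inequality each inner sum above is at most $1$. Hence $|I'|\ge\Phi/2$. Finally, the uniform vectors in~\eqref{eq:Phi} show that $\Phi\ge w(E)/(|\cX_1||\cX_2||\cX_3|)^s$.
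\end{proof}

\section{Locally correctable codes with three queries}\label{sec:lcc}

The image of a $(3,\delta)$-LCC under a linear map is again a $(3,\delta)$-LCC, with the same families $M_i$. We will pass to a sequence of quotients in which most of the code is covered by fewer and fewer subspaces.

\begin{definition}[Covering]
Let $m,k\ge1$ be real numbers. The code is \emph{$(m,k,\eta)$-covered} if there are at most $m$ subspaces of dimension at most $k$, and a set $J\subseteq[n]$ with $|J|\ge(1-\eta)n$, such that each $v_i$ with $i\in J$ lies in one of the subspaces.
\end{definition}

\subsection{Light and heavy pairs}

\begin{lemma}\label{lem:dich}
Let a $(3,\delta)$-LCC of length $n\ge16$ be $(m,k,\delta/2)$-covered, with $m\le n$ and covered set $J$. Let $I\subseteq J$ have size at least $\gamma n>0$, and put $\omega=\gamma\delta$. For all $t\ge1$ and $0<\alpha<1$ there is a subspace $W$ of one of the following two types.
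\begin{enumerate}
\item[(a)] $\dim W\le2^{30}k^5t^2\omega^{-2}$, and $v_i\in W$ for at least $\omega n/8$ indices $i\in I$.
\item[(b)] $\dim W\le(4k)^{72\alpha^{-1}\log\log n}$, and $v_i\in W$ for at least $\dfrac{\omega\sqrt t}{192\,n^{2\alpha}}\cdot\dfrac nm$ indices $i\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma=\lceil n/m\rceil$, so that $n/m\le\sigma\le2n/m$. Assign each index in $J$ to a covering subspace that contains its vector, and cut the resulting classes into \emph{clusters} of at most $\sigma$ indices. This can be done with at most $m+n/\sigma\le2m$ clusters. Let $\cX_1,\dots,\cX_4$ be disjoint copies of the set of clusters. For a cluster $x$ put $U_x=\operatorname{span}\{v_j:j\in x\}$, a space of dimension at most $k$.

Each $i\in I$ and each triple $(j_2,j_3,j_4)\in M_i$ contained in $J$ give a relation
\[
v_i+c_2v_{j_2}+c_3v_{j_3}+c_4v_{j_4}=0 .
\]
Its label is $i$, and its blocks are the clusters of $i,j_2,j_3,j_4$. At most $\delta n/2$ triples of $M_i$ meet the complement of $J$. So the number of relations is between $\omega n^2/2$ and $n^2$. Because the triples of $M_i$ are disjoint,
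\begin{equation}\label{eq:disjoint}
\#\{e:i(e)=i,\ y\in e\}\le\sigma\qquad\text{for all $i\in I$ and }y\in\cX_2\cup\cX_3\cup\cX_4 .
\end{equation}

Call a pair of distinct blocks \emph{heavy} if more than $t\sigma^2$ relations contain both. By~\eqref{eq:disjoint}, a pair with a block in $\cX_1$ lies in at most $\sigma^2$ relations, so it is not heavy.

\medskip\noindent\emph{Case 1: at least $\omega n^2/4$ relations contain no heavy pair.}
Let $\nu$ be uniform on these relations, and let $\pi_l$ be uniform on $\cX_l$. For distinct blocks $x,y$,
\[
\nu\{e:x,y\in e\}\le\frac{4t\sigma^2}{\omega n^2}\le\frac{16t}{\omega m^2}\le\frac{64t}\omega\,\pi(x)\pi(y).
\]
This gives (M2) with $p=1$, and summing over $y$ in one part gives (M1). So $\nu$ is $(1,64t/\omega)$-mixing. Theorem~\ref{thm:dim} with $q=4$ and $L=1$ gives a subspace of dimension at most
\[
4k\,(256k^2\cdot64t/\omega)^2=2^{30}k^5t^2\omega^{-2}.
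\]
It contains the vectors of at least $\omega n^2/8$ relations. Each label occurs at most $n$ times, so the subspace is of type (a).

\medskip\noindent\emph{Case 2: at least $\omega n^2/4$ relations contain a heavy pair.}
After permuting the positions $2,3,4$, we may assume that the set $E'$ of relations for which $(x_3(e),x_4(e))$ is heavy has size at least $\omega n^2/12$. Let $\mathcal P$ be the set of heavy pairs in $\cX_3\times\cX_4$. Then
\[
|\mathcal P|\le\frac{n^2}{t\sigma^2}\le\frac{m^2}t .
\]
Regard each $(y,z)\in\mathcal P$ as a single block with subspace $U_y+U_z$, and add the last two terms of each relation in $E'$. This gives a system of arity $3$ and width $2k$ on $\cX_1,\cX_2,\mathcal P$, and each of these sets has size at most $n^2$.

Give every relation the weight $1/\sigma$. Then~\eqref{eq:disjoint} implies~\eqref{eq:smooth}. Moreover
\[
w(E')\ge\frac{\omega nm}{24},\qquad
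\bigl(|\cX_1||\cX_2||\mathcal P|\bigr)^{(1+\alpha)/2}\le\Bigl(\frac{4m^4}t\Bigr)^{(1+\alpha)/2}\le\frac{4m^2n^{2\alpha}}{\sqrt t}.
\]
Apply Proposition~\ref{prp:three} with $N=n^2$. Since $\log\log n^2\le2\log\log n$, the resulting subspace is of type (b).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R\ge1$ be an integer, to be chosen at the end. Put
\[
\gamma=\frac\delta{2R},\qquad\omega=\gamma\delta,\qquad\alpha=\frac1{2R},\qquad t=\Bigl(\frac{192\,n^{2/R}}\omega\Bigr)^2,\qquad B=144R\log\log n .
\]
With these values, a subspace of type (b) has dimension at most $(4k)^B$ and accounts for at least $n^{1/R}\cdot n/m$ indices. Define
\[
m_j=n^{1-j/R},\qquad k_0=1,\qquad k_{j+1}=(4k_j)^B,\qquad \Delta=2^{33}k_R^5t^2\omega^{-3}.
\]

We claim that for $0\le j\le R$ there is a subspace $Z_j\subseteq V$ of dimension at most $j\Delta$ such that the image of the code in $V/Z_j$ is $(m_j,k_j,j\gamma)$-covered. For $j=0$ take $Z_0=0$ and cover each vector by its own span.

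Suppose the claim holds for some $j<R$, and work in $V/Z_j$. Note that $j\gamma\le\delta/2$. Start with $I$ equal to the covered set $J$. As long as $|I|\ge\gamma n$, apply Lemma~\ref{lem:dich}, record the subspace $W$, and remove from $I$ all indices with $v_i\in W$. The covering of $J$ is kept fixed during this process.

At most $8/\omega$ of the recorded subspaces have type (a), so their sum has dimension at most $\Delta$. Let $Z_{j+1}$ be the preimage of this sum in $V$. At most $m_j/n^{1/R}=m_{j+1}$ of them have type (b), and each of these has dimension at most $k_{j+1}$. Their images in $V/Z_{j+1}$ cover all removed indices, because vectors in a subspace of type (a) have become zero. If no subspace has type (b), we use the zero subspace. At most $(j+1)\gamma n$ indices remain uncovered. This proves the claim.

For $j=R$ we have $m_R=1$. So a single subspace of $V/Z_R$, of dimension at most $k_R$, contains $v_i$ for all but at most $\delta n/2$ indices. Every $M_i$ has a triple that avoids the exceptional indices. Hence this subspace contains every $v_i$, and
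\begin{equation}\label{eq:final}
d\le k_R+R\Delta=O\bigl(R\,k_R^5\,n^{8/R}\omega^{-7}\bigr)=O\bigl(R^8\,k_R^5\,n^{8/R}\delta^{-14}\bigr),
\end{equation}
with absolute implied constants.

It remains to bound $k_R$. We have $\log(4k_{j+1})\le2B\log(4k_j)$, so $\log k_R\le(2B)^R\log4$. Choose
\[
R=\Bigl\lfloor\frac{\log\log n}{6\log\log\log n}\Bigr\rfloor .
\]
For large $n$ we have $2B\le(\log\log n)^3$, and therefore $(2B)^R\le\sqrt{\log n}$. Thus $R^8k_R^5=n^{o(1/R)}$. For $n$ larger than an absolute constant, \eqref{eq:final} gives
\[
d\le\delta^{-14}n^{9/R}\le\delta^{-14}n^{60\log\log\log n/\log\log n}.
\]
The last assertion of the theorem follows because $n\ge d$ and the function $\log\log x/\log\log\log x$ is eventually increasing.
\end{proof}

\section{Two queries and private information retrieval}\label{sec:pir}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Form a system of arity $3$ whose blocks are the $d$ lines $\C v_i$, the spaces $U_a$, and the spaces $U'_b$. For each $i$ and each pair $(a,b)$ that has positive probability for $i$, write a relation $v_i+u+u'=0$ with $u\in U_a$ and $u'\in U'_b$. Give it the label $i$, and as weight $\delta N$ times the probability of $(a,b)$. Then~\eqref{eq:smooth} holds, and the total weight is $\delta Nd$. The hypotheses force $\delta\le1$, so $N\ge256$.

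Apply Proposition~\ref{prp:three} with $\alpha=\log d/(6\log N)$. Since $d\le N$, the number of labels obtained is at least
\[
\frac{\delta Nd}{2(dN^2)^{(1+\alpha)/2}}\ge\frac\delta2\,d^{1/2}N^{-3\alpha/2}=\frac\delta2\,d^{1/4}\ge d^{1/8}.
\]
The vectors $v_i$ are linearly independent, so $d^{1/8}\le(2k)^{36\alpha^{-1}\log\log N}$. Taking logarithms proves the theorem.
\end{proof}

In a \emph{linear two-server scheme}, both servers hold a database $z\in\F^d$. Each server accepts one of at most $Q$ queries, and answers with at most $k$ linear forms in $z$ that depend only on the query. To retrieve $z_i$, the user sends a random pair of queries whose answers determine $z_i$, for every $z$ and every outcome of the randomness. Privacy means that the distribution of each single query does not depend on $i$. We measure communication by $\log Q+k$. The scheme of~\cite{CGKS98} with communication $O(d^{1/3})$ works over every field.

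\begin{corollary}\label{cor:pir}
In characteristic zero, every linear two-server scheme has
\[
\log Q+k=\Omega\bigl((\log d/\log\log d)^2\bigr).
\]
\end{corollary}

\begin{proof}
We may assume that $d$ is large and that $\log Q+k\le(\log d)^2$. By Lemma~\ref{lem:pirsmooth}, Theorem~\ref{thm:two} applies with $\delta=1/2$ and $N=2\max(Q,d)$. Both $\log\log N$ and $\log(2k)$ are $O(\log\log d)$. Hence $\log N=\Omega((\log d/\log\log d)^2)$. This exceeds $\log(2d)$ for large $d$, so $N=2Q$.
\end{proof}

\section{Conclusion and open problems}\label{sec:open}

Three-query locally correctable codes in characteristic zero cannot have polynomial length. Our argument leaves the following questions open.

\begin{enumerate}
\item Is the dimension of a $(3,\delta)$-LCC over $\C$ bounded in terms of $\delta$ alone? Each round of our proof raises the dimension of the clusters to a power. This limits the number of rounds, and is the reason for the iterated logarithms in Theorem~\ref{thm:main}.

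\item Does a superpolynomial bound hold for four queries, or for three-query locally \emph{decodable} codes over $\C$? Theorem~\ref{thm:dim} applies to every arity. What is missing is an analogue of Proposition~\ref{prp:three} for longer relations.

\item Does Theorem~\ref{thm:main} hold over all fields? Theorem~\ref{thm:dim} does not. The relations $a+b+c=0$ on $\F_2^r$ are $(1,1)$-mixing and have width one, but a subspace containing half of them has dimension at least $r-1$.
\end{enumerate}

\appendix
\section{Two standard reductions}\label{app}

\begin{lemma}
It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:two} over $\C$.
\end{lemma}

\begin{proof}
Choose coordinates on the span of all the given vectors and subspaces, and choose a basis of each subspace. The hypotheses and conclusions depend only on the ranks of finitely many matrices formed from these coordinates. The entries generate a finitely generated field of characteristic zero. Such a field embeds in $\C$, and an embedding preserves ranks.
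\end{proof}

\begin{lemma}\label{lem:pirsmooth}
A linear two-server scheme with parameters $d,Q,k$ gives subspaces and random pairs as in Theorem~\ref{thm:two}, with $\delta=1/2$ and $N=2\max(Q,d)$.
\end{lemma}

\begin{proof}
Let $v_i$ be the $i$th coordinate functional on $\F^d$. Let $U_a$ and $U'_b$ be the spans of the linear forms returned by the two servers on queries $a$ and $b$. If the answers determine $z_i$, then $v_i$ vanishes on the common kernel of these forms. Hence $v_i\in U_a+U'_b$.

Put $Q'=\max(Q,d)$, and let $\mu$ be the distribution of the query to one server. It does not depend on $i$. Replace each query $a$ by $\lceil Q'\mu(a)\rceil$ copies, and let the user pick a copy uniformly. There are at most $2Q'$ copies in total, and each has probability at most $1/Q'$. Do the same for the other server, and pad both lists to length $2Q'$ with zero subspaces.
\end{proof}

\begin{thebibliography}{BGOWW18}

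\bibitem[ABS15]{ABS15} S.~Arora, B.~Barak, and D.~Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM} 62, 2015.

\bibitem[ADSW14]{ADSW14} A.~Ai, Z.~Dvir, S.~Saraf, and A.~Wigderson. Sylvester--Gallai type theorems for approximate collinearity. \emph{Forum Math. Sigma} 2, 2014.

\bibitem[AG24]{AG24} O.~Alrabiah and V.~Guruswami. Near-tight bounds for 3-query locally correctable binary linear codes via rainbow cycles. In \emph{FOCS}, 2024.

\bibitem[BDWY11]{BDWY11} B.~Barak, Z.~Dvir, A.~Wigderson, and A.~Yehudayoff. Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes. In \emph{STOC}, 2011.

\bibitem[BGOWW18]{BGOWW18} P.~B\"urgisser, A.~Garg, R.~Oliveira, M.~Walter, and A.~Wigderson. Alternating minimization, scaling algorithms, and the null-cone problem from invariant theory. In \emph{ITCS}, 2018.

\bibitem[CGKS98]{CGKS98} B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan. Private information retrieval. \emph{J. ACM} 45, 1998.

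\bibitem[DGGW20]{DGGW20} Z.~Dvir, S.~Gopi, Y.~Gu, and A.~Wigderson. Spanoids: an abstraction of spanning structures, and a barrier for LCCs. \emph{SIAM J. Comput.} 49, 2020.

\bibitem[DGOS18]{DGOS18} Z.~Dvir, A.~Garg, R.~Oliveira, and J.~Solymosi. Rank bounds for design matrices with block entries and geometric applications. \emph{Discrete Analysis}, 2018.

\bibitem[DS07]{DS07} Z.~Dvir and A.~Shpilka. Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits. \emph{SIAM J. Comput.} 36, 2007.

\bibitem[DSW17]{DSW17} Z.~Dvir, S.~Saraf, and A.~Wigderson. Superquadratic lower bound for 3-query locally correctable codes over the reals. \emph{Theory of Computing} 13, 2017. Preliminary version in \emph{STOC}, 2014.

\bibitem[Dvi11]{Dvi11} Z.~Dvir. On matrix rigidity and locally self-correctable codes. \emph{Comput. Complexity} 20, 2011.

\bibitem[ES70]{ES70} P.~Erd\H{o}s and M.~Simonovits. Some extremal problems in graph theory. In \emph{Combinatorial Theory and its Applications I}, North-Holland, 1970.

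\bibitem[GKST06]{GKST06} O.~Goldreich, H.~Karloff, L.~Schulman, and L.~Trevisan. Lower bounds for linear locally decodable codes and private information retrieval. \emph{Comput. Complexity} 15, 2006.

\bibitem[KM24]{KM24} P.~Kothari and P.~Manohar. An exponential lower bound for linear 3-query locally correctable codes. In \emph{STOC}, 2024.

\bibitem[KN79]{KN79} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, Springer, 1979.

\bibitem[KT00]{KT00} J.~Katz and L.~Trevisan. On the efficiency of local decoding procedures for error-correcting codes. In \emph{STOC}, 2000.

\bibitem[Li80]{Li80} P.~Li. On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold. \emph{Ann. Sci. \'Ecole Norm. Sup.} 13, 1980.

\bibitem[Mos60]{Mos60} J.~Moser. A new proof of De Giorgi's theorem concerning the regularity problem for elliptic differential equations. \emph{Comm. Pure Appl. Math.} 13, 1960.

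\bibitem[Tom24]{Tom24} I.~Tomon. Robust (rainbow) subdivisions and simplicial cycles. \emph{Advances in Combinatorics}, 2024.

\bibitem[WdW05]{WdW05} S.~Wehner and R.~de~Wolf. Improved lower bounds for locally decodable codes and private information retrieval. In \emph{ICALP}, 2005.

\bibitem[Woo12]{Woo12} D.~Woodruff. A quadratic lower bound for three-query linear locally decodable codes over any field. \emph{J. Comput. Sci. Technol.} 27, 2012.

\bibitem[Yan24]{Yan24} T.~Yankovitz. A stronger bound for linear 3-LCC. In \emph{FOCS}, 2024.

\end{thebibliography}
\end{document}
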